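\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\PD}{\operatorname{PD}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Periodic Reeb flows and stable equivalence\\ of closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a version of Mazur's stable equivalence theorem for closed symplectic manifolds. Two such manifolds carry negative vector bundles with symplectomorphic total spaces if and only if they are related by a homotopy equivalence that matches the symplectic classes. There is no restriction on the dimension, the fundamental group or the periods of the forms. The sphere bundles are contact manifolds with periodic Reeb flow, and over simply connected bases we classify them in a stable range. As an application, a single contact manifold can carry arbitrarily many periodic Reeb flows that are topologically but not smoothly conjugate.
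\end{abstract}

\section{Introduction}

The orbit space of a periodic Reeb flow is a closed symplectic manifold or orbifold. A basic problem is to decide how much of it is remembered by the contact structure alone. The usual approach is to compute Floer theoretic invariants, see the survey \cite{KvK}. For instance, Uebele \cite{Ue} showed, under an index condition, that the principal orbit is an invertible element of Rabinowitz--Floer homology, and discussed whether the resulting module structure can tell contact manifolds apart.

This paper solves the problem in a stable range, by solving the corresponding stable classification problem for closed symplectic manifolds. Earlier results on stabilization include the following.
\begin{itemize}
\item Tangentially homotopy equivalent closed manifolds become diffeomorphic after multiplication by $\RR^m$, for $m$ large (Mazur \cite{Ma}).
\item Tangentially homotopy equivalent Liouville manifolds become symplectomorphic after multiplication by $\CC^m$ (Eliashberg--Gromov \cite{EG}, see also \cite{EOY}). The proof shrinks compact sets with the Liouville flow, so it depends on exactness.
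\item Closed symplectic manifolds can remain distinct after multiplication by $S^2$ even when the products are diffeomorphic, because of Gromov--Witten invariants (Ruan \cite{Ru}).
\end{itemize}

We stabilize by negative vector bundles, in the sense familiar from \cite{We,Oa}. Let $(B,\omega)$ be a closed symplectic manifold and $\pi\colon V\to B$ a Hermitian vector bundle with a unitary connection. The connection extends the standard Liouville form of the fibers to a one-form $\alpha$ on $V$. If the curvature is negative (see Section~\ref{sec_setup}), then
\[
\sigma=\pi^*\omega+d\alpha
\]
is symplectic on all of $V$. Moreover, $\alpha$ is a contact form on the unit sphere bundle $S(V)$, and its Reeb flow is the rotation of the fibers. Throughout, base manifolds are connected and of positive dimension, and contactomorphisms preserve coorientations.

\begin{thm}\label{thm_main}
For closed symplectic manifolds $(B,\omega)$ and $(B',\omega')$, the following are equivalent.
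\begin{enumerate}
\item[(i)] There is a homotopy equivalence $h\colon B\to B'$ with $h^*[\omega']=[\omega]$.
\item[(ii)] There are negative vector bundles $V\to B$ and $V'\to B'$ such that $(V,\sigma)$ and $(V',\sigma')$ are symplectomorphic.
\end{enumerate}
Given $h$ as in (i), the symplectomorphism can be chosen homotopic to $h$. If $h$ is simple, then in addition $S(V)$ and $S(V')$ can be taken to be contactomorphic.
\end{thm}

Thus the homotopy type and the class $[\omega]$ are the only stable invariants of a closed symplectic manifold. If $h$ also respects the tangent bundles, the bundles can be written down. Suppose that $B$ is simply connected and $[\omega]$ is integral, and let $L$ be the line bundle with curvature $-2\pi i\omega$. Put
\[
X_{k,N}(B)=(L^{-k}\otimes\CC^N,\sigma),\qquad Y_{k,N}(B)=\bigl(S(L^{-k}\otimes\CC^N),\ker\alpha\bigr).
\]
Then $Y_{k,N}(B)$ is the Boothby--Wang manifold over $(B\times\CP^{N-1},k\omega\oplus\omega_{FS})$, where lines have area one. Write $K(B)$ for complex $K$-theory.

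\begin{thm}\label{thm_products}
For each $d$ there is a number $N_0$ with the following property. Let $(B,\omega)$ and $(B',\omega')$ be closed, simply connected, integral symplectic manifolds of dimension $2d$. Then, for all sufficiently large $k$ and all $N\geq N_0$:
\begin{enumerate}
\item[(i)] $X_{k,N}(B)$ and $X_{k,N}(B')$ are symplectomorphic if and only if some homotopy equivalence $h\colon B\to B'$ satisfies $h^*[\omega']=[\omega]$ and $h^*[TB']=[TB]\in K(B)$.
\item[(ii)] $Y_{k,N}(B)$ and $Y_{k,N}(B')$ are contactomorphic if and only if some homotopy equivalence $h\colon B\to B'$ satisfies $h^*([TB']+N[L'^{-k}])=[TB]+N[L^{-k}]\in K(B)$.
\end{enumerate}
\end{thm}

In particular, these manifolds can forget the diffeomorphism type of $B$.

\begin{cor}\label{cor_flows}
For every $m$ there is a closed, simply connected contact manifold with $m$ contact forms whose Reeb flows are periodic and topologically conjugate, but pairwise not smoothly conjugate. Its dimension does not depend on $m$.
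\end{cor}

\begin{cor}\label{cor_surfaces}
There are a del Pezzo surface and a surface of general type, each with a direct sum of negative holomorphic line bundles, such that the two K\"ahler total spaces are symplectomorphic and the two sphere bundles are contactomorphic.
\end{cor}

The first of these total spaces is a rational variety, while the second is not even rationally connected.

The proof has two parts. First, we add to $\alpha$ a term that is linear on the fibers and obtain a subcritical Weinstein structure $\lambda$ on $V$. The model for this step is algebraic: a torsor under a negative bundle can be an affine variety, as in Jouanolou's trick and in the subcritical polarizations of Biran and Cieliebak \cite{BC}. For a general $B$ we build the linear term from Donaldson's peak sections \cite{Do}. The $h$-principle of Cieliebak and Eliashberg \cite{CE} then compares the exact forms $d\lambda$ and $d\lambda'$.

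Second, we return to the non-exact forms. We show that $(V,\sigma)$ is symplectomorphic to $(V,\pi^*\omega+s\,d\lambda)$ for every $s\geq1$, by maps that push any compact set towards the zero section as $s\to\infty$. These maps substitute for the missing Liouville flow. They allow us to run Mazur's telescope argument, in the form used for exact manifolds in \cite{EG,EOY}.

Three limitations should be stated. We give no bound on $k$ that is uniform in $B$, so Corollary~\ref{cor_flows} does not produce infinitely many such flows. Trivial bundles are covered only for a special class of bases (Corollary~\ref{cor_flat}). Finally, $Y_{k,N}(B)$ has non-zero first Chern class for large $k$, so the results do not bear on the Brieskorn manifolds of \cite{Ue}.

Section~\ref{sec_exact} constructs the form $\lambda$. Section~\ref{sec_classification} proves a general classification theorem and deduces Theorems~\ref{thm_main} and~\ref{thm_products}. Section~\ref{sec_examples} contains the examples.

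\section{Exact forms on negative vector bundles}\label{sec_exact}

\subsection{General setup}\label{sec_setup}

Let $(B,\omega)$ be closed of dimension $2d$. Fix a Riemannian metric and an almost complex structure $J$ tamed by $\omega$. Let $\pi\colon V\to B$ be a Hermitian bundle of rank $N$, with unitary connection $\nabla$ and curvature $R$. We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product and put $\omega_V(a,b)=\langle ia,b\rangle$, so that $\omega_V(a,ib)=\langle a,b\rangle$. The closed disc bundle of radius $r$ is $D(r)$.

Let $w$ be the tautological section of $\pi^*V$. Then $\nabla w$ is the vertical projection $TV\to\pi^*V$. We often omit $\pi^*$ from the notation. Define
\[
\alpha=\tfrac12\,\omega_V(w,\nabla w),\qquad \Omega_w(u,v)=\tfrac12\,\omega_V\bigl(w,R(u,v)w\bigr).
\]
The bundle is \emph{negative} if, for some $J$ as above, $\Omega_w(v,Jv)>0$ for all non-zero $w$ and $v$.

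For a one-form $\theta$ on $B$ with values in $V$, put
\begin{gather*}
\beta=\omega_V(w,\theta),\qquad \lambda=\alpha+\beta,\qquad \eta=\nabla w+\theta,\\
\Theta_w(u,v)=-\omega_V(\theta u,\theta v)+\omega_V\bigl(w,d^\nabla\theta(u,v)\bigr)+\Omega_w(u,v).
\end{gather*}
Since $d^\nabla(\nabla w)=Rw$, we have
\begin{align*}
d\alpha(a,b)&=\omega_V(\nabla_aw,\nabla_bw)+\Omega_w(a,b),\\
d\beta(a,b)&=\omega_V(\nabla_aw,\theta b)+\omega_V(\theta a,\nabla_bw)+\omega_V\bigl(w,d^\nabla\theta(a,b)\bigr).
\end{align*}
Completing the square gives
\begin{equation}\label{eq_square}
d\lambda(a,b)=\omega_V(\eta a,\eta b)+\Theta_w(\pi_*a,\pi_*b),\qquad \lambda=\tfrac12\,\omega_V(w,\eta)+\tfrac12\,\beta.
\end{equation}
Note that $(\pi_*,\eta)\colon TV\to\pi^*(TB\oplus V)$ is an isomorphism. For $\theta=0$ and $V$ negative, \eqref{eq_square} shows that $\sigma$ is symplectic, and that $d\alpha$ is symplectic off the zero section with radial Liouville field. Hence $\alpha$ is a contact form on $S(V)$.

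\begin{defn}\label{def_deformable}
We call $\theta$ a \emph{deformation form} if $\theta\circ J=-i\theta$ and there is $c>0$ such that
\begin{equation}\label{eq_positive}
\Theta_w(v,Jv)=|\theta v|^2+\omega_V\bigl(w,d^\nabla\theta(v,Jv)\bigr)+\Omega_w(v,Jv)\geq c|v|^2
\end{equation}
for all $w$ and $v$. The bundle $V$ is \emph{deformable} if it has a deformation form for some $J$ tamed by~$\omega$.
\end{defn}

Replacing $\theta$ by $t\theta$ replaces $\Theta_w$ by $t^2\Theta_{w/t}$. So $t\theta$ is again a deformation form for $t>0$. Letting $t\to0$ gives $\Omega_w(v,Jv)\geq0$, so $\sigma$ is symplectic on every deformable bundle. Also, \eqref{eq_positive} is preserved if we add to $V$ a bundle that is negative for the same $J$.

\subsection{The Liouville field and its non-exact analog}

In this subsection and the next, $\theta$ is a deformation form. The letter $C$ denotes various constants independent of $w$.

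\begin{lem}\label{lem_field}
For $a\geq0$ and $s>0$, the form $\rho=a\,\pi^*\omega+s\,d\lambda$ is symplectic. The vector field $Z$ defined by $\iota_Z\rho=\lambda$ vanishes on the zero section and satisfies
\[
\frac{|w|^2}{s}\leq d|w|^2(Z)\leq C\,\frac{|w|^2}{s}.
\]
\end{lem}

\begin{proof}
Put $Q=a\omega+s\Theta_w$. It tames $J$, so $\rho$ is non-degenerate by \eqref{eq_square}. With $\zeta=\pi_*Z$, the same formula turns $\iota_Z\rho=\lambda$ into
\[
\eta Z=\frac{w}{2s},\qquad Q(\zeta,v)=\tfrac12\,\omega_V(w,\theta v)\quad\text{for all }v.
\]
Taking $v=J\zeta$ and using $\theta J=-i\theta$, we get $Q(\zeta,J\zeta)=-\tfrac12\langle w,\theta\zeta\rangle$. Therefore
\[
d|w|^2(Z)=2\langle w,\eta Z-\theta\zeta\rangle=\frac{|w|^2}{s}+4\,Q(\zeta,J\zeta).
\]
This proves the lower bound. Finally, $sc|\zeta|^2\leq Q(\zeta,J\zeta)\leq C|w||\zeta|$ gives $|\zeta|\leq C|w|/s$, and the remaining claims follow.
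\end{proof}

Write $\rho_s=\pi^*\omega+s\,d\lambda$, and define $Z_s$ by $\iota_{Z_s}\rho_s=\lambda$. By Lemma~\ref{lem_field}, the time-dependent field $-Z_s$ integrates to diffeomorphisms $\Phi_s$ of $V$, for $s\geq1$, with $\Phi_1=\mathrm{id}$. They satisfy
\begin{equation}\label{eq_shrink}
\Phi_s^*\rho_s=\rho_1,\qquad s\mapsto|\Phi_s(w)|\text{ is non-increasing},\qquad |\Phi_s(w)|^2\leq|w|^2/s.
\end{equation}

\begin{lem}\label{lem_moser}
There is a symplectomorphism $(V,\sigma)\to(V,\rho_1)$ isotopic to the identity. If $V$ is also negative, then $\ker\alpha$ and $\ker\lambda$ are isotopic contact structures on $S(V)$.
\end{lem}

\begin{proof}
Apply \eqref{eq_square} to $t\theta$, for $t\in[0,1]$. The forms $\sigma_t=\pi^*\omega+d(\alpha+t\beta)$ are symplectic, since their horizontal parts $Q_t$ satisfy $Q_t(v,Jv)\geq\omega(v,Jv)$. The Moser field $U_t$, defined by $\iota_{U_t}\sigma_t=-\beta$, and its projection $u=\pi_*U_t$ satisfy
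\[
\nabla_{U_t}w=-t\,\theta u,\qquad Q_t(u,\cdot)=-\omega_V(w,\theta\,\cdot).
\]
Hence $|u|\leq C|w|$ and $\bigl|d|w|^2(U_t)\bigr|\leq C|w|^2$. So $U_t$ is complete, which proves the first claim.

For $t>0$, Lemma~\ref{lem_field} with $a=0$ shows that the Liouville field of $\alpha+t\beta$ is transverse to $S(V)$. For negative $V$ this also holds at $t=0$. The second claim now follows from Gray's theorem.
\end{proof}

\subsection{A subcritical Weinstein structure}

Recall that a Weinstein structure consists of a Liouville form with complete Liouville field $Z$, and an exhausting Morse function $\phi$ with $d\phi(Z)\geq\delta(|Z|^2+|d\phi|^2)$ for a positive function $\delta$. It is subcritical if all indices are less than half the dimension.

\begin{prop}\label{prop_weinstein}
Let $N\geq d+1$. There are functions $g$ and $\phi$ on $V$, with $g=0$ and $\phi=|w|^2$ outside $D(\frac12)$, such that $(\lambda+dg,\phi)$ is a subcritical Weinstein structure.
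\end{prop}

\begin{proof}
Let $Z$ be the Liouville field of $\lambda$. It is complete by Lemma~\ref{lem_field}. Choose a Morse function $f$ on $B$ with gradient $A$, and a function $\chi$ supported in $D(\frac12)$ and equal to one on $D(\frac14)$. Put $g_0=-\chi\,\omega_V(w,\theta A)$ and define $U$ by $\iota_Ud\lambda=dg_0$.

Along the zero section, the formulas for $d\alpha$ and $d\beta$ give $\iota_Ad\lambda=-\omega_V(\nabla w,\theta A)=dg_0$. So $U=A$ there, and on $D(\frac14)$ we have
\[
d|w|^2(U)=O(|w|^2),\qquad \pi_*U=A+O(|w|),\qquad \pi_*Z=O(|w|).
\]
Set $g=\varepsilon g_0$ and $\phi=|w|^2+\varepsilon^2\chi f$. The Liouville field of $\lambda+dg$ is $Z+\varepsilon U$. For small $\varepsilon>0$, on $D(\frac14)$,
\[
d\phi(Z+\varepsilon U)\geq(1-C\varepsilon)|w|^2-C\varepsilon^2|w||A|+\varepsilon^3|A|^2\geq\tfrac12\bigl(|w|^2+\varepsilon^3|A|^2\bigr).
\]
Both $|Z+\varepsilon U|$ and $|d\phi|$ are $O(|w|+|A|)$, so the required inequality holds there. Outside $D(\frac14)$ we have $d\phi(Z+\varepsilon U)\geq|w|^2-C\varepsilon>0$.

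The critical points of $\phi$ are those of $f$ on the zero section. They are non-degenerate, of index at most $2d<d+N$.
\end{proof}

\subsection{Existence of deformation forms}

The next proof uses the peak sections and the coloring argument of \cite{Do}. No transversality theory is needed.

\begin{prop}\label{prop_existence}
There is $N_0\geq d+1$, depending only on $d$, with the following property. Let $\omega_0$ be a symplectic form compatible with $J$, and let $L$ be a Hermitian line bundle with curvature $-2\pi i\omega_0$. Then $L^{-k}\otimes\CC^{N_0}$ has a deformation form for all sufficiently large $k$.
\end{prop}

\begin{proof}
We measure lengths in the metric $2\pi k\,\omega_0(\cdot,J\cdot)$. For a unit vector $v$ we then have $\Omega_w(v,Jv)=\frac12|w|^2$. So every antilinear $\theta$ satisfies
\begin{equation}\label{eq_enough}
\Theta_w(v,Jv)\geq|\theta v|^2-\tfrac12\,|d^\nabla\theta(v,Jv)|^2.
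\end{equation}
Fix an integer $r\geq3$ so large that $M=2(8r+1)^{2d}$ satisfies $9Me^{-(r-1)^2/2}\leq\frac14$, and put $N_0=dM$.

\emph{The local model.} On the trivial line bundle over $\CC^d$, the connection $d+\frac14\sum_j(\bar z_j\,dz_j-z_j\,d\bar z_j)$ has curvature $i\sum_j dx_j\wedge dy_j$. The section $e=e^{-|z|^2/4}$ satisfies $\nabla e=-\frac12 e\sum_jz_j\,d\bar z_j$. Hence $d^\nabla(e\,d\bar z_j)$ has type $(0,2)$ and vanishes on every pair $(v,iv)$. Choose a function $\chi$ supported in $\{|z|<r\}$, equal to one on $\{|z|\leq r-1\}$, with $|d\chi|\leq2$. The $\CC^d$-valued form $\vartheta=\chi e\,(d\bar z_1,\dots,d\bar z_d)$ satisfies, for unit vectors $v$,
\[
|d^\nabla\vartheta(v,iv)|\leq2e^{-(r-1)^2/4},\qquad |\vartheta v|=e^{-|z|^2/4}\ \text{ if }|z|\leq r-1.
\]

\emph{Transfer to $B$.} Around each $p\in B$, choose a Darboux chart for $\omega_0$ in which $J$ is standard at $p$. By compactness, the charts can be chosen with uniform size and uniform bounds on their derivatives. Dilating by $\sqrt{2\pi k}$ gives Darboux charts for $2\pi k\omega_0$. On the ball of radius $r$, the structure $J$ and the metric converge in $C^1$ to the standard ones as $k\to\infty$, uniformly in $p$. On this ball, $L^{-k}$ has the same curvature as the model, so the two are isomorphic as bundles with connection.

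Let $\theta_p=\frac12(\vartheta+i\,\vartheta\circ J)$ be the $J$-antilinear part of $\vartheta$, extended by zero to a form with values in $L^{-k}\otimes\CC^d$. It converges to $\vartheta$ in $C^1$. So for large $k$ it is supported within distance $2r$ of $p$, and for unit vectors $v$,
\[
|d^\nabla\theta_p(v,Jv)|\leq3e^{-(r-1)^2/4},\qquad |\theta_pv|\geq\tfrac12\ \text{ within distance $1$ of $p$}.
\]

\emph{Assembly.} Let $\Lambda\subset B$ be a maximal set of points with mutual distances at least one. Every point of $B$ is within distance one of $\Lambda$. For large $k$, comparison of volumes shows that a ball of radius $4r$ contains at most $M$ points of $\Lambda$. We can therefore partition $\Lambda$ into sets $\Lambda_1,\dots,\Lambda_M$, in each of which all distances exceed $4r$. Put
\[
\theta=\Bigl(\sum_{p\in\Lambda_1}\theta_p,\ \dots,\ \sum_{p\in\Lambda_M}\theta_p\Bigr).
\]
The terms of each sum have disjoint supports. Hence $|\theta v|^2\geq\frac14$ and $|d^\nabla\theta(v,Jv)|^2\leq\frac14$ for all unit vectors $v$. By \eqref{eq_enough}, $\Theta_w(v,Jv)\geq\frac18$.
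\end{proof}

\section{The stable classification}\label{sec_classification}

Throughout this section, primes denote the objects attached to a second bundle $V'\to B'$. We identify homotopy classes of maps $V\to V'$ with those of maps $B\to B'$.

\begin{thm}\label{thm_general}
Let $V$ and $V'$ be deformable bundles of rank $N\geq d+1$ over closed symplectic manifolds $(B,\omega)$ and $(B',\omega')$ of dimension $2d$. Let $h\colon B\to B'$ be a homotopy equivalence with
\begin{equation}\label{eq_formal}
h^*[TB'\oplus V']=[TB\oplus V]\in K(B).
\end{equation}
\begin{enumerate}
\item[(i)] If $h^*[\omega']=[\omega]$, there is a symplectomorphism $(V,\sigma)\to(V',\sigma')$ homotopic to $h$.
\item[(ii)] If $h$ is simple and both bundles are negative, then $(S(V),\ker\alpha)$ and $(S(V'),\ker\alpha')$ are contactomorphic.
\end{enumerate}
\end{thm}

\subsection{Comparing the exact forms}

We use the following result from \cite[Chapter~14 and Proposition~11.8]{CE}, see also \cite[Theorem~2.2 and Section~4]{EOY}.

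\begin{thm}[Cieliebak--Eliashberg]\label{thm_CE}
Let $(\lambda_0,\phi_0)$ and $(\lambda_1,\phi_1)$ be subcritical Weinstein structures on the same open manifold or compact domain of dimension at least six. Suppose that $d\lambda_0$ and $d\lambda_1$ are homotopic through non-degenerate two-forms. Then the structures are Weinstein homotopic. For an open manifold, there is consequently a diffeomorphism $\psi$ isotopic to the identity such that $\psi^*\lambda_1-\lambda_0$ is exact. For a domain, the contact structures on the boundary are isotopic.
\end{thm}

The connection identifies $TV$ with $\pi^*(TB\oplus V)$, and so gives an almost complex structure $J_V=J\oplus i$ on $V$. It is tamed by $\sigma$. By \eqref{eq_square}, $d\lambda$ tames the homotopic structure obtained by using $\eta$ in place of $\nabla w$. The next lemma is Mazur's theorem, with the almost complex structures kept track of.

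\begin{lem}\label{lem_smooth}
Under assumption \eqref{eq_formal}, there is a diffeomorphism $V\to V'$ homotopic to $h$ that pulls $J_{V'}$ back to a structure homotopic to $J_V$. If $h$ is simple, there is such a diffeomorphism $D(1)\to D'(1)$.
\end{lem}

\begin{proof}
The bundles in \eqref{eq_formal} have rank greater than $d$, so they are isomorphic. We obtain a fiberwise complex isomorphism $F\colon TB\oplus V\to TV'$ covering $h\colon B\to B'\subset V'$.

By Hirsch's theorem \cite{Hi}, $F|_{TB}$ is homotopic through monomorphisms to the differential of an immersion $j\colon B\to\Int D'(1)$. As $\dim V'>4d$, we may take $j$ to be an embedding. The homotopy extends to a homotopy of $F$ through real isomorphisms, whose end identifies $V$ with the normal bundle of $j$. Thus $j$ extends to an embedding $j\colon D(1)\to\Int D'(1)$ whose differential along $B$ is homotopic to $F$. Since $V$ retracts to $B$, any diffeomorphism that agrees with $j$ near $B$ has the required properties.

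The embedding $j$ is a homotopy equivalence, and both zero sections have codimension $2N\geq4$. So $D'(1)\setminus j(\Int D(1))$ is an $h$-cobordism of dimension at least six, and its torsion vanishes if $h$ is simple. In that case it is a product by the $s$-cobordism theorem \cite{Mi}. In general, it becomes diffeomorphic to $S(V)\times[0,1)$ once the outer boundary is removed \cite{St}. Absorbing these collars gives the two diffeomorphisms.
\end{proof}

Combining Lemma~\ref{lem_smooth}, Proposition~\ref{prop_weinstein} and Theorem~\ref{thm_CE}, we get a diffeomorphism homotopic to $h$,
\begin{equation}\label{eq_Psi}
\Psi\colon V\to V',\qquad \Psi^*\lambda'=\lambda+dg,
\end{equation}
for some function $g$. If $h$ is simple, the same results applied to the disc bundles show that $(S(V),\ker\lambda)$ and $(S(V'),\ker\lambda')$ are contactomorphic. Together with Lemma~\ref{lem_moser}, this proves Theorem~\ref{thm_general}(ii).

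\subsection{Back to the non-exact forms}

We have no control over $\Psi$ at infinity, so Moser's argument cannot be applied globally. Instead, we apply it on one compact set and enlarge that set with the maps $\Phi_s$.

Assume that $h^*[\omega']=[\omega]$. Then $\Psi^*\pi'^*\omega'=\pi^*\omega+d\mu$ for a one-form $\mu$, and so $\Psi^*\rho'_s=\rho_s+d\mu$. Choose radii $r$ and $r'$ with
\begin{equation}\label{eq_radii}
\Psi(D(1))\subset\Int D'(r'),\qquad D'(r')\subset\Psi(\Int D(r)).
\end{equation}
On $D(r+1)$ we have $\rho_s+\tau\,d\mu=s\,(d\lambda+O(1/s))$ for $\tau\in[0,1]$. For large $s$ these forms are symplectic there, and the vector fields defined by
\[
\iota_{U_{s,\tau}}(\rho_s+\tau\,d\mu)=-\mu
\]
are $O(1/s)$. Integrating in $\tau$ gives embeddings $m_{s,\tau}\colon D(r)\to D(r+1)$ with $m_{s,\tau}^*(\rho_s+\tau\,d\mu)=\rho_s$. They depend smoothly on $s$ and tend to the inclusion as $s\to\infty$. Fix $s_1\geq 1$ so large that, for $s\geq s_1$, they are defined and \eqref{eq_radii} holds with $\Psi\circ m_{s,1}$ in place of $\Psi$.

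Put $D_s(a)=\Phi_s^{-1}(D(a))$, and likewise in $V'$. By \eqref{eq_shrink}, for each $a>0$ these compact domains increase with $s$, and their interiors exhaust the total space. We obtain a smooth family of symplectic embeddings
\[
f_s=(\Phi'_s)^{-1}\circ\Psi\circ m_{s,1}\circ\Phi_s\colon\ (D_s(r),\rho_1)\longrightarrow(V',\rho'_1),\qquad s\geq s_1,
\]
which satisfy
\begin{equation}\label{eq_nested}
f_s(D_s(1))\subset\Int D'_s(r'),\qquad D'_s(r')\subset f_s(\Int D_s(r)).
\end{equation}

\begin{lem}\label{lem_flux}
For $s_1\leq a<b$, the isotopy $f_s|_{D_a(r)}$, $s\in[a,b]$, is exact.
\end{lem}

\begin{proof}
Let $\gamma$ be a loop in $D_a(r)$. As $b$ is arbitrary, it suffices to show that the cylinder $(s,u)\mapsto f_s(\gamma(u))$ has $\rho'_1$-area zero. Consider the closed forms
\[
\Xi'=\pi'^*\omega'+d(s\lambda')\ \text{ on }V'\times[a,b],\qquad \Xi=\pi^*\omega+d(s\lambda+\tau\mu)\ \text{ on }V\times[a,b]\times[0,1],
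\]
and the map
\[
\Gamma(s,\tau,u)=\bigl(m_{s,\tau}(\Phi_s(\gamma(u))),\,s,\,\tau\bigr).
\]
The vector field $\partial_s-Z'_s$ lies in the kernel of $\Xi'$. Hence $\Xi'$ pulls back to $\rho'_1$ under $(x,s)\mapsto(\Phi'_s(x),s)$. By \eqref{eq_Psi}, $(\Psi\times\mathrm{id})^*\Xi'=\Xi|_{\tau=1}+ds\wedge dg$, and the last term integrates to zero over any family of loops parametrized by $s$. So the area in question is the integral of $\Gamma^*\Xi$ over the face $\tau=1$.

On the face $\tau=0$, the vector $\partial_s\Gamma=\partial_s-Z_s$ lies in the kernel of $\Xi|_{\tau=0}$. On the faces $s=a$ and $s=b$, the vector $\partial_\tau\Gamma=\partial_\tau+U_{s,\tau}$ lies in the kernel of the restriction $\rho_s+\tau\,d\mu+d\tau\wedge\mu$ of $\Xi$. Thus $\Gamma^*\Xi$ vanishes on these three faces, and Stokes' theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_general}(i)]
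By Lemma~\ref{lem_moser}, it suffices to find a symplectomorphism $(V,\rho_1)\to(V',\rho'_1)$ homotopic to $h$. We choose $s_1<s_2<\dots$ tending to infinity so that the sets $K_j=D_{s_j}(r)$ and $K'_j=D'_{s_j}(r')$ satisfy
\begin{equation}\label{eq_track}
f_s(K_j)\subset\Int K'_{j+1}\qquad\text{for all }s\in[s_j,s_{j+1}].
\end{equation}
To do this, given $s_j$, choose $t\geq s_j$ with $K_j\subset D_t(1)$. Then choose $s_{j+1}\geq t+1$ so large that $\Int K'_{j+1}$ contains the compact set $\bigcup_{s\in[s_j,t]}f_s(K_j)$. For $s\in[t,s_{j+1}]$ we have $K_j\subset D_s(1)$, so \eqref{eq_nested} gives $f_s(K_j)\subset\Int D'_s(r')\subset\Int K'_{j+1}$. This proves \eqref{eq_track}.

By Lemma~\ref{lem_flux}, the isotopy in \eqref{eq_track} is generated by Hamiltonians on the domains $f_s(K_j)$. Extending them and cutting off, we get a Hamiltonian diffeomorphism $G_j$ of $V'$, supported in $K'_{j+1}$, with $f_{s_{j+1}}=G_j\circ f_{s_j}$ on $K_j$. Define
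\[
f=G_1^{-1}\circ\dots\circ G_{j-1}^{-1}\circ f_{s_j}\qquad\text{on }K_j.
\]
These definitions are compatible, so $f$ is a symplectic embedding of $V$ into $V'$. Each $G_i$ with $i<j$ is supported in $K'_j$ and hence preserves it. By \eqref{eq_nested}, $f(K_j)$ therefore contains $K'_j$, so $f$ is onto. Finally, $f$ agrees with $f_{s_1}$ near the zero section, so it is homotopic to $h$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Since $[\sigma]=\pi^*[\omega]$, (ii) implies (i). Conversely, let $h$ be as in (i). The two manifolds have the same dimension $2d$.

Perturb $\omega$ and $\omega'$ slightly, by closed forms whose classes correspond under $h$, so that their classes become rational. After multiplying by a common integer, we get integral symplectic forms $\omega_0$ and $\omega'_0$ with $h^*[\omega'_0]=[\omega_0]$. If the perturbation is small, they have compatible almost complex structures $J$ and $J'$ that are tamed by $\omega$ and $\omega'$. Choose line bundles $L$ and $L'$ with $h^*L'\cong L$ and with curvatures $-2\pi i\omega_0$ and $-2\pi i\omega'_0$.

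We next absorb the difference of the tangent bundles into negative bundles. Write
\[
[TB]-h^*[TB']=[G]-\ell,
\]
where $G=h^*G'$ for a bundle $G'$ of rank $\ell$ on $B'$. Choose unitary connections on $G$ and $G'$, and $m\geq1$ so that $G\otimes L^{-j}$ and $G'\otimes L'^{-j}$ are negative for $J$ and $J'$ whenever $j\geq m$.

The class $x=[L^{-1}]$ satisfies $(1-x)^{d+1}=0$ in $K(B)$. Hence $x^{-m}$ is a polynomial in $x$ with integer coefficients. Multiplying by $x^m$ gives
\begin{equation}\label{eq_unit}
1=[P]-[Q],
\end{equation}
where $P$ and $Q$ are direct sums of bundles $L^{-j}$ with $j\geq m$. Let $P'$ and $Q'$ be the corresponding sums on $B'$. The bundles
\[
E=(G\otimes Q)\oplus P^{\oplus\ell},\qquad E'=(G'\otimes P')\oplus Q'^{\oplus\ell}
\]
are negative, and $h^*[E']-[E]=([G]-\ell)([P]-[Q])=[TB]-h^*[TB']$. In particular, they have the same rank.

For large $k$, Proposition~\ref{prop_existence} shows that
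\[
V=(L^{-k}\otimes\CC^{N_0})\oplus E,\qquad V'=(L'^{-k}\otimes\CC^{N_0})\oplus E'
\]
are negative and deformable. They satisfy \eqref{eq_formal}, so Theorem~\ref{thm_general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_products}]
Take $N_0$ and $k$ as in Proposition~\ref{prop_existence}, and put $V=L^{-k}\otimes\CC^N$ and $V'=L'^{-k}\otimes\CC^N$. As the bases are simply connected, all homotopy equivalences are simple, and $L$ is determined by $[\omega]$. So the conditions are sufficient by Theorem~\ref{thm_general}.

A symplectomorphism preserves the symplectic class and the complex tangent bundle. It therefore induces a homotopy equivalence $h$ that satisfies $h^*[\omega']=[\omega]$ and \eqref{eq_formal}. Then $h^*V'\cong V$, and the condition in (i) follows.

Let $\psi\colon S(V)\to S(V')$ be a contactomorphism. Since $N>d$, the bundle $S(V)$ has a section $j$, and the projections of both sphere bundles induce isomorphisms on $\pi_i$ for $i\leq2d$. The same is then true for $h=\pi'\circ\psi\circ j$. As $B$ and $B'$ have dimension $2d$, Whitehead's theorem shows that $h$ is a homotopy equivalence. Finally, $\ker\alpha\oplus\CC\cong\pi^*(TB\oplus V)$ as complex bundles on $S(V)$, and likewise on $S(V')$. This gives \eqref{eq_formal}.
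\end{proof}

\section{Examples}\label{sec_examples}

\subsection{Exotic four-manifolds}

We use the knot surgery of Fintushel and Stern \cite{FS}. Let $X$ be an elliptic K3 surface with an integral K\"ahler form $\omega_X$, and let $T$ be a smooth fiber. For a knot $\kappa$ with exterior $E_\kappa$, the manifold $X_\kappa$ is obtained by replacing a neighborhood $T\times D^2$ by $S^1\times E_\kappa$, with the longitude of $\kappa$ glued to $\partial D^2$. It is simply connected, and its non-zero Seiberg--Witten invariants are, up to sign, the non-zero coefficients of the Alexander polynomial of $\kappa$.

If $\kappa$ is fibered of genus $g$, then $X_\kappa$ is a symplectic sum in the sense of \cite{Go}. Its symplectic form $\omega_\kappa$ agrees with $\omega_X$ away from the surgery region, and its first Chern class is $-2g\PD[T]$. Here $T$ also denotes a nearby fiber.

\begin{lem}\label{lem_four}
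For every $m$ there are pairwise non-diffeomorphic, simply connected, closed, integral symplectic four-manifolds $B_1,\dots,B_m$, any two of which are related by a homeomorphism that preserves the symplectic class and the $K$-theory class of the tangent bundle.
\end{lem}

\begin{proof}
By \cite{Bu}, every monic Alexander polynomial belongs to a fibered knot. So there are fibered knots $\kappa_j$ of genus two with polynomials $t^2+jt-(2j+1)+jt^{-1}+t^{-2}$. The manifolds $B_j=X_{\kappa_j}$ are distinguished by the largest absolute value $2j+1$ of their Seiberg--Witten invariants.

The standard degree one map from $E_{\kappa_j}$ to the solid torus induces a degree one map $p_j\colon B_j\to X$ that is the identity outside the surgery region. Both manifolds are simply connected with the same Euler characteristic, so $p_j$ is a homotopy equivalence. It satisfies $p_j^*\PD[T]=\PD[T]$.

The class $[\omega_{\kappa_j}]-p_j^*[\omega_X]$ vanishes outside the surgery region, and $H_2(S^1\times E_{\kappa_j};\RR)$ is spanned by $[T]$. Hence this class equals $c_j\PD[T]$ for some real $c_j$. The torus $T$ has a symplectic product neighborhood $T\times D^2$. Adding to the symplectic form a non-negative, compactly supported two-form from $D^2$ increases $c_j$ by any desired amount. So we may assume that $c_1,\dots,c_m$ are equal to one integer.

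The isometries $p_i^*(p_j^*)^{-1}$ now preserve the symplectic classes and the first Chern classes. By Freedman's theorem \cite{Fr}, they are induced by orientation preserving homeomorphisms. These also preserve the second Chern class, which is the Euler class. On a closed four-manifold, rank and Chern classes determine a class in $K$-theory.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_flows}]
Take $B_1,\dots,B_m$ from Lemma~\ref{lem_four}, and let $N=N_0$ for $d=2$. By Theorem~\ref{thm_products}, the manifolds $Y_{k,N}(B_j)$ are all contactomorphic for large $k$. They are simply connected of dimension $2N+3$.

On each of them, consider the contact form $\alpha/H$ with $H=2|w_1|^2+|w_2|^2+\dots+|w_N|^2$. Its Reeb flow is
\[
(w_1,\dots,w_N)\longmapsto(e^{4it}w_1,e^{2it}w_2,\dots,e^{2it}w_N).
\]
The homeomorphisms of Lemma~\ref{lem_four} lift to continuous unitary isomorphisms of the line bundles, so these flows are topologically conjugate. The points of minimal period $\pi/2$ form the submanifold $\{w_2=\dots=w_N=0\}$, whose orbit space is $B_j$. A smooth conjugacy between two of the flows would therefore induce a diffeomorphism $B_i\to B_j$.
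\end{proof}

\begin{rmk}
In the same way, Theorem~\ref{thm_products}(i) gives one symplectic manifold with $m$ semifree Hamiltonian circle actions that have proper moment maps and are topologically conjugate, but whose fixed point sets are pairwise not diffeomorphic.
\end{rmk}

\subsection{A rational surface and a surface of general type}

\begin{proof}[Proof of Corollary~\ref{cor_surfaces}]
Let $B$ be a del Pezzo surface of degree one. Catanese and LeBrun \cite{CL} constructed a simply connected surface $B'$ with ample canonical bundle, $p_g=0$ and $K_{B'}^2=1$. Put $L=K_B^{-1}$ and $L'=K_{B'}$. Equip them with positively curved metrics, and the surfaces with the corresponding K\"ahler forms.

Both intersection forms have signature $(1,8)$, and both $c_1(L)$ and $c_1(L')$ are characteristic of square one. Their orthogonal complements are thus even, unimodular and negative definite of rank eight, hence isometric. So there is an orientation preserving homotopy equivalence $h\colon B\to B'$ with $h^*L'\cong L$.

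Comparing Chern characters gives $[TB]-h^*[TB']=[L]-[L^{-1}]$. Multiplying by \eqref{eq_unit} with $m=2$, we can write this class as $h^*[E']-[E]$, where $E$ and $E'$ are direct sums of negative powers of $L$ and $L'$. Now apply Theorem~\ref{thm_general} to $(L^{-k}\otimes\CC^{N_0})\oplus E$ and $(L'^{-k}\otimes\CC^{N_0})\oplus E'$ for large $k$. We use the Chern connections, so $\sigma$ and $\sigma'$ are K\"ahler forms.
\end{proof}

\subsection{Trivial bundles}

Definition~\ref{def_deformable} allows the curvature to vanish. In some cases this yields Mazur's theorem in its original, untwisted form.

\begin{cor}\label{cor_flat}
Let $(B,\omega)$ and $(B',\omega')$ be compact K\"ahler manifolds with globally generated cotangent bundles, for example submanifolds of complex tori. For large $N$, the products $B\times\CC^N$ and $B'\times\CC^N$ are symplectomorphic if and only if some homotopy equivalence $h\colon B\to B'$ satisfies $h^*[\omega']=[\omega]$ and $h^*[TB']=[TB]$.
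\end{cor}

\begin{proof}
Necessity is clear. For sufficiency, let $a_1,\dots,a_N$ be holomorphic one-forms that generate the cotangent bundle of $B$, with $N\geq d+1$. They are closed, since $B$ is compact K\"ahler. The $\CC^N$-valued form $\theta=(\bar a_1,\dots,\bar a_N)$ is closed, antilinear and fiberwise injective. So it is a deformation form for the trivial connection. The same holds on $B'$, and Theorem~\ref{thm_general}(i) applies.
\end{proof}

\end{document}
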